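# Generic ordinarity from monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a family of smooth projective varieties over a number field with full symplectic or orthogonal monodromy is generically ordinary modulo every large prime. For an arbitrary family we show that, at a set of primes of positive density, the only obstruction to generic ordinarity is the Lie algebra of flat infinitesimal isometries. This proves the ordinarity conjecture whenever that Lie algebra has Hodge type $(0,0)$. We also determine, at every large prime, the generic Newton polygon of any abelian scheme with maximal monodromy. Finally, we prove for every polynomial an inequality of $D$-module lengths asked for by Bitoun.

## 1. Introduction

Bitoun [Bi] computed the $D$-module length of the local cohomology of an isolated hypersurface singularity in large characteristic. For a cone, it matches a length in characteristic zero exactly when Frobenius is bijective on the top coherent cohomology of the base. Whether this happens for infinitely many primes is a case of the following conjecture. A crystalline cohomology group is *ordinary* if its Newton and Hodge polygons agree.

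**Ordinarity conjecture.** *Let $Y$ be a smooth projective complex variety, with a model over a finitely generated ring $B\subset\mathbb C$. The closed points at which $H^n$ of the fibre is ordinary are Zariski dense in $\operatorname{Spec}B$.*

For abelian varieties this is attributed to Serre. It implies the weak ordinarity conjecture of Mustață and Srinivas. The latter governs the comparison of multiplier ideals with test ideals [MS], and of Du Bois with $F$-injective singularities [BST].

### Previous results

Galois-theoretic methods prove the conjecture for elliptic curves, abelian surfaces [O1], K3 surfaces [JR, BZ], and abelian varieties with special Mumford–Tate groups [No, Pi]. Generic ordinarity is known for certain universal families, such as complete intersections [Il]. Shimura varieties of Hodge type are generically $\mu$-ordinary [We, Wo].

Much less is known for families that are not universal. Katz conjectured in 2018 that $y^2=x^d-dx+t$ is generically ordinary for large $p$. Zhu proved this in 2026, with an explicit bound, by computing Hasse–Witt matrices [Z1]. She extended it to $y^2=h(x)+t$ for Zariski-general $h$ of odd degree [Z2]. The paper [Z1] asks whether large monodromy alone forces a hyperelliptic family to be generically ordinary.

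### New results

Let $K\subset\mathbb C$ be a number field and $S$ a smooth, geometrically connected, quasi-projective $K$-variety. Let $f:X\to S$ be smooth and projective, with geometrically connected fibres of dimension $d$ and a relatively ample class $\eta$. Fix $n\le d$ and put $Q(a,b)=\int ab\,\eta^{d-n}$.

Let $V$ be either $R^nf_*\mathbb Q$ or its *variable part*, the orthogonal complement of the monodromy invariants. Let $G$ be the identity component of the Zariski closure of the monodromy on a fibre $V_s$. It is semisimple [D1, 4.2.9]. We call $V$ *generically ordinary* at a prime of $K$ if its crystalline realization is ordinary on a dense open subset of the reduction of $S$.

**Theorem A.** *Suppose $G=\mathrm{Sp}(V_s,Q)$ or $G=\mathrm{SO}(V_s,Q)$. Then $V$ is generically ordinary at all but finitely many primes. At these primes, the orders of vanishing of the Hasse invariants are bounded independently of the prime and of the point.*

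For an arbitrary family, put
$$\mathfrak z=\{\xi\in\operatorname{End}V_s:\ \xi\text{ commutes with }G,\ \ Q(\xi a,b)+Q(a,\xi b)=0\}.$$
This is a Hodge structure of weight $0$. It has a crystalline realization, and both are constant on a finite cover of $S$ (§2).

**Theorem B.** *For every family there is a number field $E\supset K$ with the following property. If $p$ is large and splits completely in $E$, and $v\mid p$ is a prime of $E$, then $V$ is generically ordinary at $v$ if and only if $\mathfrak z$ is ordinary at $v$.*

*In particular, suppose $\mathfrak z$ has type $(0,0)$, as it does when $G$ acts absolutely irreducibly. Then $V$ is generically ordinary at a set of primes of positive density.*

Every smooth projective complex variety is the geometric generic fibre of such a family. Generic ordinarity at infinitely many primes gives a dense set of ordinary closed points. So Theorem B, with $V=R^nf_*\mathbb Q$, proves the ordinarity conjecture in degree $n$ whenever $\mathfrak z$ has type $(0,0)$.

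The next theorem treats all large primes. The Lie algebra $\mathfrak g$ of $G$ also has a crystalline realization. Frobenius permutes the conjugacy classes of cocharacters of the adjoint group, that is, its dominant cocharacters. Let $\bar\mu$ be the average of the orbit of the Hodge cocharacter.

**Theorem C.**

1. *For every family and every large $p$, the generic slopes of Frobenius on $\mathfrak g$ are the weights of $\bar\mu$.*
2. *Let $X\to S$ be an abelian scheme and $V=R^1f_*\mathbb Q$. Suppose $G$ is the derived group of the generic Mumford–Tate group $\mathrm{MT}$. For every large $p$ and every embedding $\iota:\overline{\mathbb Q}\to\overline{\mathbb Q}_p$, the generic Newton polygon at the corresponding prime is $\mu$-ordinary. That is, its slopes are the weights on $V$ of the average of the $\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$-conjugates of the dominant Hodge cocharacter of $\mathrm{MT}$. In particular it is ordinary if $p$ splits completely in the reflex field.*

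**Corollary D.**

1. *The ordinarity conjecture holds for every complex abelian variety that is not defined over $\overline{\mathbb Q}$ and whose adjoint Mumford–Tate group is $\mathbb Q$-simple.*
2. *Let $X\to S$ be a family of Calabi–Yau threefolds ($h^{1,0}=h^{2,0}=0$) with $h^{2,1}>0$, whose Kodaira–Spencer map is surjective at some point. At a set of primes of positive density, the general fibre is ordinary in all degrees, hence Frobenius split.*
3. *Let $Y\subset\mathbb P^r_K$ be smooth, projective and geometrically connected, of dimension at least $2$. At all but finitely many primes, the vanishing cohomology of a general hyperplane section is ordinary.*
4. *Let $h\in K[x]$ have degree at least $3$, simple critical points and distinct critical values. Then $y^2=h(x)+t$ is generically ordinary at all but finitely many primes.*

We also answer the first part of [Bi, Question 1], which was known for isolated singularities by [Bi] and [MO]. For a nonconstant $g\in\mathbb C[x_1,\dots,x_n]$, let $N_g$ be the $D$-submodule of $H^1_g(\mathbb C[x])$ generated by the class of $1/g$.

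**Theorem E.** *There is a finitely generated ring $B\subset\mathbb C$ containing the coefficients of $g$ such that, for every closed point $u$ of $\operatorname{Spec}B$,*
$$\operatorname{length}_{D_{k(u)}}H^1_{g_u}(k(u)[x])\le\operatorname{length}_{D_{\mathbb C}}N_g .$$

We do not prove the full ordinarity conjecture. Our method gives nothing new for a single variety over a number field, and we do not make the excluded primes explicit.

### The method

In characteristic zero, finitely many derivatives of the Plücker coordinates of the Hodge filtration span a monodromy-stable subbundle. This remains true modulo large primes. The conjugate filtration is horizontal, so it cannot stay in special position with respect to the Hodge filtration unless it does so with respect to all monodromy translates.

Differentiating the Hasse invariant goes back to Igusa [Ig] and was developed by Ogus [O2]. Urbanik [Ur] and Urbanik–Yang [UY] transfer jets of period maps to large characteristic to study unlikely intersections. The control of components of a group by a congruence on Frobenius, used in §5, is a device of Serre.

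## 2. Preliminaries

### 2.1. Conventions

Spread everything out over $R=\mathcal O_K[1/N]$. We enlarge $N$ finitely many times, and "large $p$" means $p\nmid N$. We assume that:

- $R$ is unramified over $\mathbb Z$, and all primes at most $2d+3$ divide $N$;
- $S/R$ is smooth with geometrically connected fibres;
- the relative Hodge cohomology is locally free, and the Hodge–de Rham spectral sequence degenerates.

Let $(\mathcal H,\nabla,F^\bullet,Q)$ be the de Rham realization of $V$, with $Q$ perfect. Given $R\to k=\overline{\mathbb F}_p$, put $W=W(k)$ and $L=W[1/p]$, with Frobenius $\sigma$.

If a cocharacter $\mu$ acts on a module $M$, write $M_i$ for its weight spaces, and $M_{\le j}$, $M_{>j}$ for their sums. In a reductive group, $P_\mu$ denotes the parabolic subgroup whose Lie algebra has $\mu$-weights $\ge0$. It preserves each $M_{>j}$, while $P_{-\mu}$ preserves each $M_{\le j}$. Over $W$,
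$$\mu(p)P_\mu(W)\mu(p)^{-1}\subset P_\mu(W).\tag{1}$$

### 2.2. Crystalline cohomology

First let $V=R^nf_*\mathbb Q$. If $\tilde x\in S(W)$ lifts $x\in S(k)$, then $M=\mathcal H_{\tilde x}$ equals $H^n_{\rm crys}(X_x/W)$. Its Frobenius satisfies $Q(\varphi a,\varphi b)=p^n\sigma Q(a,b)$. We use three standard facts.

**(F1)** We have $\sum_ip^{-i}\varphi(F^iM)=M$ [Ma, FM]. So if $\mu$ splits the Hodge filtration, then
$$\varphi=\tau\circ\mu(p)$$
for a $\sigma$-linear automorphism $\tau$ of $M$.

**(F2)** The conjugate filtration $\mathcal C_\bullet$ on $\mathcal H|_{S_k}$ consists of horizontal subbundles [Ka]. The fibre of $\mathcal C_j$ at $x$ is $\tau M_{\le j}$ modulo $p$ [BO, 8.26].

**(F3)** Let $M$ be any $W$-lattice graded by $\mu$, and let $\tau$ be a $\sigma$-linear automorphism of $M$. The slopes of $\tau\mu(p)$ are the weights of $\mu$ if and only if $M_{>j}$ and $\tau M_{\le j}$ are complementary modulo $p$ for all $j$ [D3, 1.3.2].

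Thus $x$ is ordinary if and only if none of the *Hasse invariants*
$$h_j=\det(F^{j+1}\to\mathcal H/\mathcal C_j)$$
vanishes at $x$.

Let $I_r$ be the $K$-vector space of horizontal sections of $\mathcal H_K^{\otimes r}$.

**Lemma 2.1.** *Fix $r$. The space $I_r\otimes\mathbb C$ is the space of monodromy invariants. For large $p$, evaluation at any $\tilde x\in S(W)$ identifies $I_r\otimes_KL$ with a $\varphi$-stable subspace of $M^{\otimes r}[1/p]$. This subspace depends only on $x$. The induced Frobenius on $I_r\otimes L$ does not depend on $x$.*

*Proof.* Let $Y$ be a smooth projective compactification of the $r$-fold fibre power $X^r_K$ over $S_K$. Restriction followed by the Künneth projection gives a map $H^{nr}_{\rm dR}(Y)\to I_r$. By the theorem of the fixed part [D1, 4.1.1], its image over $\mathbb C$ consists of all the invariants. This proves the first assertion and shows that the map is surjective.

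Spread out $X^r\subset Y$. The composite
$$H^{nr}_{\rm crys}(Y_k/W)[1/p]\twoheadrightarrow I_r\otimes L\hookrightarrow M^{\otimes r}[1/p]$$
is pullback along $X_x^r\to Y_k$ followed by the Künneth projection. So it depends only on $x$ and commutes with Frobenius. The first arrow does not depend on $x$. ∎

The case $r=1$ shows that the orthogonal projector onto the variable part commutes with $\varphi$. This projector is horizontal, preserves $F^\bullet$, and is integral after enlarging $N$. Hence everything above also holds for the variable part, and for its pullback to any étale $S$-scheme.

### 2.3. The monodromy group scheme

For Theorems B and C we may enlarge $K$ and pull $V$ back to a connected étale $S$-scheme. This changes neither $G$, nor $\mathfrak z$, nor the generic Newton polygons. So we may assume that the Zariski closure of the monodromy is $G$.

Since $G$ is reductive and $V$ is self-dual, $G$ is the pointwise stabilizer of its invariants in $V_s^{\otimes r}$ for $r\le r_0$, for some $r_0\ge2$ [D4, 3.1]. Let $\mathbf G\subset\mathrm{GL}(\mathcal H_K)$ be the pointwise stabilizer of the spaces $I_r$, $r\le r_0$. Over $S(\mathbb C)$ it is locally constant with fibre $G_{\mathbb C}$. It therefore spreads out to a semisimple closed subgroup scheme of $\mathrm{GL}(\mathcal H)$. Its Lie algebra $\mathfrak g\subset\mathcal End(\mathcal H)$ is a horizontal subbundle.

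At each complex point the invariants are sub-Hodge structures. So the Hodge cocharacter splits $F^\bullet$, preserves these spaces $I_r$, and scales $Q$ by $t^n$. Gradings with these properties form a scheme of finite type over $K(S)$. It is nonempty, as one sees from an embedding $K(S)\to\mathbb C$. After another étale base change, we may therefore assume that such a cocharacter $\mu$ is given over $S$. We may also assume that there is a point $s\in S(R)$.

Both $\mu$ and, by Lemma 2.1, $\varphi$ preserve the spaces $I_r\otimes L$. Hence both normalize $\mathbf G_{\tilde x,L}$.

The de Rham realization of $\mathfrak z$ is the space of horizontal infinitesimal isometries of $\mathcal H_K$. Under $Q$ it is the symmetric or the alternating part of $I_2$. So $\operatorname{Ad}\varphi$ acts on $\mathfrak z\otimes L$, independently of $x$. We call $\mathfrak z$ *ordinary* if each integer $i$ occurs as a slope with multiplicity $\dim\mathfrak z^{i,-i}$.

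The saturated lattices $\mathfrak g_{\tilde x}$ and $\mathfrak z_{\tilde x}$ in $\operatorname{End}M$ are graded by $\mu$ and stable under $\operatorname{Ad}\tau$. Thus (F3) applies to them. In particular, if $\mathfrak z$ has type $(0,0)$, it is ordinary at every large prime.

## 3. The transversality lemma

In this section $(\mathcal H,\nabla)$ is any vector bundle on $S$ with an integrable connection relative to $R$, and $\mathcal F\subset\mathcal H$ is any subbundle. Let $\mathbf G\subset\mathrm{GL}(\mathcal H)$ be a smooth closed subgroup scheme. Assume that its fibre at each point of $S(\mathbb C)$ lies in the Zariski closure of the monodromy group at that point.

**Lemma 3.1.** *After enlarging $N$, there is an integer $m$ with the following property. Take any $R\to k$, any open $U\subset S_k$, and any horizontal subbundle $\mathcal C\subset\mathcal H|_U$. Suppose that*
$$g\mathcal F_x+\mathcal C_x=\mathcal H_x\quad\text{for some }x\in U(k)\text{ and }g\in\mathbf G_x(k).$$
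*Then some maximal minor of $\mathcal F\to\mathcal H/\mathcal C$ vanishes to order at most $m$ at $x$. In particular $\mathcal F+\mathcal C=\mathcal H$ on a dense open subset of $S_k$.*

The point is that $N$ and $m$ do not depend on $\mathcal C$, which need not lift to characteristic zero.

*Proof.* For $0\le c\le\operatorname{rk}\mathcal F$, let $\mathcal E_{c,m}\subset\bigwedge^c\mathcal H$ be the $\mathcal O_S$-submodule generated by the sections
$$\nabla_{\partial_1}\cdots\nabla_{\partial_i}w,\qquad 0\le i\le m,$$
where $w$ is a local section of $\bigwedge^c\mathcal F$ and the $\partial_j$ are vector fields on $S/R$. By noetherianity these increasing chains stabilize, say at $m$. Put $\mathcal E_c=\mathcal E_{c,m}$. It is stable under $\nabla$.

Over $K$, a coherent $\nabla$-stable submodule is a subbundle. Its complex fibres are stable under monodromy, hence under $\mathbf G$. After enlarging $N$, each $\mathcal E_c$ is a subbundle over $S$. It is $\mathbf G$-stable, because $\mathbf G$ is reduced and flat over $R$.

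Now let $\mathcal C$, $x$, $g$ be as in the statement, and put $c=\operatorname{rk}(\mathcal H/\mathcal C)$. The map
$$\pi:\textstyle\bigwedge^c\mathcal H|_U\to\det(\mathcal H/\mathcal C)$$
is horizontal. Suppose $\pi(w)$ vanishes to order greater than $m$ at $x$ for every section $w$ of $\bigwedge^c\mathcal F$. A derivative lowers the order by at most one, so $\pi_x$ kills the fibre $\mathcal E_{c,x}$.

This fibre contains $\bigwedge^c\mathcal F_x$ and is stable under $g$. Hence $\pi_x$ kills $\bigwedge^c(g\mathcal F_x)$. This contradicts the surjectivity of $g\mathcal F_x\to\mathcal H_x/\mathcal C_x$. The last assertion follows because $S_k$ is irreducible. ∎

## 4. Proof of Theorem A

We may assume $V\ne0$. Let $\mathbf G$ be $\mathrm{Sp}(\mathcal H)$ or $\mathrm{SO}(\mathcal H)$. We apply Lemma 3.1 to each pair $F^{j+1}$, $\mathcal C_j$. It suffices to find, for every $x\in S(k)$, an element $g\in\mathbf G_x(k)$ with
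$$gF_x^{j+1}\oplus\mathcal C_{j,x}=\mathcal H_x\quad\text{for all }j.\tag{2}$$

Lift $x$ to $W$. Split the Hodge filtration so that $Q(M_i,M_j)=0$ unless $i+j=n$, which is possible because $p$ is odd. Then $Q(\tau a,\tau b)=\sigma Q(a,b)$.

Choose a homogeneous basis $(e_a)$ of $M/pM$ whose Gram matrix has entries in $\mathbb F_p$. The $k$-linear map $g$ with $ge_a=\tau e_a$ is an isometry. It carries $M_{\le j}$ modulo $p$ to $\mathcal C_{j,x}$, so it satisfies (2). This settles the symplectic case.

In the orthogonal case we also need $\det g=1$. If $M_{n/2}\neq0$, we compose $g$, if necessary, with a reflection in a vector of weight $n/2$.

Suppose $M_{n/2}=0$. Then $F^{n/2}=F^{n/2+1}$ is horizontal by Griffiths transversality. So $\mathrm{SO}(V_s)$ preserves a complex subspace of half the dimension, which forces $\operatorname{rk}V=2$. This is impossible because $\mathrm{SO}_2$ is not semisimple. ∎

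## 5. Proof of Theorem B

Make the reductions of §2.3.

**Necessity.** Suppose some $x\in S(k)$ is ordinary. Then $\operatorname{End}M$ is ordinary, since its slopes and weights are the differences of those of $M$. By (F3), $(\operatorname{End}M)_{>j}$ and $\operatorname{Ad}(\tau)(\operatorname{End}M)_{\le j}$ meet trivially modulo $p$. The same then holds in the saturated sublattice $\mathfrak z_{\tilde x}$, where the two subspaces have complementary dimensions. So $\mathfrak z$ is ordinary.

**Choice of $E$.** We work at the point $s\in S(R)$. Let $\mathcal N$ be the $K$-group of similitudes of $(\mathcal H_s,Q)$ that normalize $\mathbf G_s$, and let $\mathcal G$ be its identity component. Derivations of a semisimple Lie algebra are inner. So $\mathcal G$ is the product of $\mathbf G_s$ and its connected centralizer in the similitude group. Thus $\mathcal G$ is reductive, and
$$\operatorname{Lie}\mathcal G=\mathfrak g_s\oplus\mathfrak z\oplus(\text{scalars}).\tag{3}$$
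The cocharacter $\mu$ takes values in $\mathcal G$. Spread $\mathcal G$ out to a closed reductive subgroup scheme of $\mathrm{GL}(\mathcal H_s)$, so that $\mathbf G_s$ is normal in it and (3) holds over $R$.

Let $E/K$ be a finite extension whose absolute Galois group acts trivially modulo $3$ on $H^n(X_{\bar s},\mathbb Z_3)/\text{torsion}$. Let $p$ be large and split completely in $E$, and let $v\mid p$. Then $K_v=\mathbb Q_p$. So Frobenius at $s$ has the form $\varphi_0\otimes\sigma$, with $\varphi_0$ a linear endomorphism of $\Lambda=\mathcal H_s\otimes_R\mathbb Z_p$. By §2.3, $\varphi_0\in\mathcal N(\mathbb Q_p)$.

**Frobenius lies in $\mathcal G$.** The geometric Frobenius at $v$ is congruent to $1$ modulo $3$. Its eigenvalues on $H^n(X_{\bar s},\mathbb Q_3)$ therefore lie in the torsion-free group $1+3\overline{\mathbb Z}_3$. By [KM], crystalline Frobenius on $H^n$ has the same characteristic polynomial, which has rational coefficients. So the eigenvalues of $\varphi_0$ generate a torsion-free group $\Gamma$.

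The Zariski closure of $\varphi_0^{\mathbb Z}$ is geometrically the product of a unipotent group and a diagonalizable group with character group $\Gamma$. It is therefore connected, and $\varphi_0\in\mathcal G(\mathbb Q_p)$. By (F1),
$$\tau_0:=\varphi_0\,\mu(p)^{-1}\in\mathcal G(\mathbb Q_p)\cap\mathrm{GL}(\Lambda)=\mathcal G(\mathbb Z_p).$$

**Sufficiency.** Suppose $\mathfrak z$ is ordinary at $v$, and work over $k$. By (F3), $\mathfrak z_{>0}+\operatorname{Ad}(\tau_0)\mathfrak z_{\le0}=\mathfrak z$. Consider the subgroup $P'=\mathbf G_sP_\mu$ of $\mathcal G_k$. Its Lie algebra contains $\mathfrak g_s$, $\mathfrak z_{>0}$ and the scalars. By (3),
$$\operatorname{Lie}P'+\operatorname{Ad}(\tau_0)\operatorname{Lie}P_{-\mu}=\operatorname{Lie}\mathcal G_k.$$
Hence the double coset $P'\tau_0P_{-\mu}$ is open. So is $P'P_{-\mu}$. Since $\mathcal G_k$ is irreducible, they coincide.

Write $\tau_0=gab$ with $g\in\mathbf G_s(k)$, $a\in P_\mu(k)$ and $b\in P_{-\mu}(k)$. Then
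$$\mathcal C_{j,s}=ga\,(\Lambda\otimes k)_{\le j},\qquad gF^{j+1}_s=ga\,(\Lambda\otimes k)_{>j}.$$
So (2) holds at the reduction of $s$. By Lemma 3.1, no $h_j$ vanishes identically on $S_k$. This proves the equivalence.

The last assertion of the theorem follows from Chebotarev's theorem and the last sentence of §2.3. If $G$ acts absolutely irreducibly, then $\mathfrak z=0$ by Schur's lemma. ∎

## 6. Proof of Theorem C

Make the reductions of §2.3. We now apply Lemma 3.1 to subbundles defined by the iterates of Frobenius.

### 6.1. Part (1)

Spread out $\mathbf A=\operatorname{Aut}(\mathfrak g)^0$ to an adjoint semisimple closed subgroup scheme of $\mathrm{GL}(\mathfrak g)$, with Lie algebra $\mathfrak g$. Its complex fibres are the images of those of $\mathbf G$. Enlarge $N$ so that Lemma 3.1 holds for the bundle $\mathfrak g$, the subbundle $F^0\mathfrak g=\mathfrak g_{\ge0}$, and the group $\mathbf A$.

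Fix $\tilde x\in S(W)$. In this subsection $\varphi,\tau,\mu$ denote the adjoint actions on $\mathfrak g_{\tilde x}$, and $\mathcal K=\mathbf A_{\tilde x}(W)$. Choose a Borel pair over $W$ for which $\mu$ is dominant.

The map $\tau$ is a $\sigma$-linear automorphism of the Lie algebra $\mathfrak g_{\tilde x}$, so it normalizes $\mathbf A_{\tilde x}$. All Borel pairs are conjugate under $\mathcal K$. Hence $\tau=c\tau_1$, where $c\in\mathcal K$ and $\tau_1$ preserves our pair.

Define an action $\theta$ on cocharacters of the torus by $\tau_1\lambda(p)\tau_1^{-1}=(\theta\lambda)(p)$. It comes from a permutation of the simple roots. So it preserves dominance, and $\theta^e=1$ for $e=(\operatorname{rk}G)!$. Put
$$\nu_m=\theta\mu+\theta^2\mu+\dots+\theta^m\mu.$$
Then $\nu_e=e\bar\mu$ and $\nu_{2e}=2e\bar\mu$.

For $m\ge1$, let $\mathfrak q_m(x)$ be the image in $\mathfrak g_x$ of $\varphi^m(\mathfrak g_{\tilde x})\cap\mathfrak g_{\tilde x}$. By Lemma 2.1 it does not depend on the lift. The Cartan decomposition gives
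$$\varphi^m=c_1\lambda(p)c_2\tau_1^m,\qquad c_1,c_2\in\mathcal K,$$
with $\lambda$ dominant. For any such expression,
$$\mathfrak q_m(x)=\operatorname{Ad}(c_1)\operatorname{Lie}P_{-\lambda}\pmod p.\tag{4}$$

**Step 1.** *For each $m$, we have $F^0\mathfrak g_x+\mathfrak q_m(x)=\mathfrak g_x$ on a dense open subset of $S_k$.*

Let $\mathcal R$ be the $p$-adic completion of the ring of an affine open subset of $S_W$ meeting $S_k$. Choose a Frobenius lift $\Phi$ on $\mathcal R$. The $m$-th iterate of crystalline Frobenius is a horizontal isomorphism
$$(\Phi^m)^*\mathcal End(\mathcal H)[1/p]\to\mathcal End(\mathcal H)[1/p].$$
At the Teichmüller lift of a point $x$, it specializes to $\varphi^m$. So it carries $(\Phi^m)^*\mathfrak g[1/p]$ onto $\mathfrak g[1/p]$, because an element of $\mathcal R$ vanishing at all Teichmüller lifts is zero.

Let $\mathcal L$ be the image of $(\Phi^m)^*\mathfrak g$. It is stable under $\nabla$. Apply the theory of elementary divisors over the discrete valuation ring $\mathcal R_{(p)}$. After shrinking the open set, we get a basis $(e_i)$ of $\mathfrak g$ with $\mathcal L=\bigoplus p^{a_i}\mathcal Re_i$.

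The reduction of $\mathcal L\cap\mathfrak g$ in $\mathfrak g/p$ is the subbundle spanned by the $e_i$ with $a_i\le0$. It is horizontal, and its fibre at $x$ is $\mathfrak q_m(x)$.

By (4), both $F^0\mathfrak g_x$ and $\mathfrak q_m(x)$ are Lie algebras of parabolic subgroups. So for some $g\in\mathbf A_x(k)$, the algebras $gF^0\mathfrak g_x$ and $\mathfrak q_m(x)$ contain opposite Borel subalgebras. Their sum is then $\mathfrak g_x$, and Lemma 3.1 proves Step 1.

Let $U$ be the intersection of these open sets for $1\le m<2e$. From now on $x\in U(k)$.

**Step 2.** *For $1\le m\le2e$, we have $\varphi^m\in\mathcal K\,\nu_m(p)\,\mathcal K\,\tau_1^m$.*

For $m=1$, $\varphi=c\tau_1\mu(p)=c\,\nu_1(p)\tau_1$. Suppose $m<2e$ and $\varphi^m=c_1\nu_m(p)c_2\tau_1^m$.

By (4) and Step 1, the double coset $P_\mu c_1P_{-\nu_m}$ is open in $\mathbf A_x$. Since $\mu$ and $\nu_m$ are dominant, $P_\mu P_{-\nu_m}$ is open too, so the two coincide. The multiplication map $P_\mu\times P_{-\nu_m}\to\mathbf A_{\tilde x}$ is smooth. By Hensel's lemma, $c_1=ab$ with $a\in P_\mu(W)$ and $b\in P_{-\nu_m}(W)$. Hence
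$$\mu(p)c_1\nu_m(p)=\big(\mu(p)a\mu(p)^{-1}\big)\cdot(\mu+\nu_m)(p)\cdot\big(\nu_m(p)^{-1}b\,\nu_m(p)\big).$$
By (1), the outer factors lie in $\mathcal K$. Now $\varphi^{m+1}=c\tau_1\,\mu(p)c_1\nu_m(p)\,c_2\tau_1^m$ and $\theta(\mu+\nu_m)=\nu_{m+1}$. This completes the induction.

**Step 3.** Let $a_1\le\dots\le a_r$ be the weights of $e\bar\mu$ on $\mathfrak g$, and put $\psi=\varphi^e$. By Step 2, $\psi$ has elementary divisors $p^{a_i}$ and $\psi^2$ has elementary divisors $p^{2a_i}$.

Suppose $a_i<a_{i+1}$. The operator $u=p^{-(a_1+\dots+a_i)}\bigwedge^i\psi$ is integral. Modulo $p$, it has rank one and nonzero square, so it is not nilpotent. Thus $u$ has a slope equal to $0$.

It follows that the Newton polygon of $\psi$ passes through every vertex of its Hodge polygon. It is convex and lies on or above the Hodge polygon, so the two are equal. Dividing by $e$ proves (1). ∎

### 6.2. Part (2)

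Choose finitely many tensors $t_\alpha$ in spaces $V^{\otimes a}\otimes V^{\vee\otimes a}$ whose stabilizer is $\mathrm{MT}$. They are monodromy invariant and are Hodge classes at every point. Hodge classes on abelian varieties are absolute Hodge [D4], so their de Rham components at $s$ are defined over $\overline K$. By Lemma 2.1, after enlarging $K$ they are horizontal sections over $S_K$.

Their stabilizer spreads out to a reductive group scheme $\mathcal M\subset\mathrm{GL}(\mathcal H)$ with derived group $\mathbf G$. In §2.3 we may also require that $\mu$ takes values in $\mathcal M$.

Let $x\in U(k)$. Since $S$ is smooth, $x$ has a lift $\tilde x\in S(W)$ defined over a number field $K'\subset L$. We use the theorem of Blasius and Wintenberger [Bl]: on an abelian variety over a number field, de Rham components of Hodge tensors defined over that field are fixed by crystalline Frobenius at places of good reduction.

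Thus $\varphi$ and $\tau$ fix the $t_\alpha$. By Lang's theorem, $M^{\tau=1}$ is a $\mathbb Z_p$-form of $M$. It gives a reductive $\mathbb Z_p$-form of $\mathcal M_{\tilde x}$, in which $\varphi=\sigma(\mu)(p)\,\sigma$.

Let $\nu$ be the dominant Newton cocharacter of $\varphi$. Let $\bar\mu$ now be the Frobenius average of $\mu$ in $\mathcal M_{\tilde x}$. Mazur's inequality for reductive groups [RR, Theorem 4.2] says that $\delta=\bar\mu-\nu$ is a nonnegative combination of positive coroots. Consider the form
$$\beta(\lambda,\lambda')=\sum_{\text{roots }\alpha}\langle\alpha,\lambda\rangle\langle\alpha,\lambda'\rangle.$$
By part (1), $\nu$ and $\bar\mu$ have the same weights on $\mathfrak g$. Therefore
$$0=\beta(\bar\mu,\bar\mu)-\beta(\nu,\nu)=\beta(\delta,\delta)+2\beta(\delta,\nu).$$
We have $\beta(\delta,\nu)\ge0$ because $\nu$ is dominant. Also $\beta$ is positive definite on the span of the coroots. Hence $\nu=\bar\mu$.

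It remains to identify $\bar\mu$. Use $\iota$ to regard $K'$ as a subfield of $\mathbb C$. The isomorphisms from the Betti to the de Rham cohomology of $X_{\tilde x}$ that match the $t_\alpha$ form an $\mathrm{MT}$-torsor over $K'$. Every geometric point of it carries the conjugacy class of the Hodge cocharacter to that of $\mu$, because the complex comparison isomorphism does.

By Steinberg's theorem the torsor has an $L$-point. In this trivialization $\varphi=b\sigma$ with $b\in\mathrm{MT}(L)$. So $\varphi$ acts on conjugacy classes of cocharacters as $\sigma$ does. Since $\mathrm{MT}_L\cong\mathcal M_{\tilde x,L}$ is split, $\bar\mu$ is the Galois average in the statement. ∎

## 7. Proof of Corollary D

**(1)** Write the abelian variety $A$ as the fibre of an abelian scheme over $S$ at a generic complex point. By [D4], the Hodge tensors of $A$ are absolute Hodge, so they are fixed by a finite index subgroup of the monodromy. Hence $\mathrm{MT}(A)$ is the generic Mumford–Tate group.

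The group $G$ is a normal $\mathbb Q$-subgroup of $\mathrm{MT}^{\rm der}$ [An]. If $G$ were trivial, the Hodge structure would be locally constant, and $A$ would be isomorphic to a fibre over a $\overline{\mathbb Q}$-point. So $G=\mathrm{MT}^{\rm der}$, and Theorem C(2) applies.

**(2)** In every degree other than $3$ there is at most one Hodge type, so ordinarity is automatic. Let $V=R^3f_*\mathbb Q$ and make the reductions of §2.3. By Theorem B, it suffices to show that $\mathfrak z$ has type $(0,0)$. The Kodaira–Spencer hypothesis gives:

(∗) Every flat subbundle containing $F^3$ contains $F^2$.

Since $\mathfrak z$ is real, it suffices to rule out a nonzero $\xi\in\mathfrak z_{\mathbb C}$ of type $(r,-r)$ with $r>0$. Such a $\xi$ is flat and kills $F^3$. So $F^2\subset\ker\xi$, and $J=\operatorname{im}\xi=(\ker\xi)^\perp$ lies in $F^2$. The flat subbundle $J$ is compatible with the Hodge decomposition. As $h^{3,0}=1$, either $J\subset H^{2,1}$ or $J\supset F^3$.

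If $J\subset H^{2,1}$, then $\ker\xi\supset H^{0,3}$. Applying (∗) to the complex conjugate of $\ker\xi$ gives $\ker\xi\supset\overline{F^2}$. Then $\xi=0$, a contradiction.

If $J\supset F^3$, then $J=F^2=\ker\xi$. So $\xi:V_{\mathbb C}/F^2\to F^2$ is an isomorphism of degree $r$, which forces $r=2$ and $h^{2,1}=1$. Now $Q(\xi a,b)$ is a flat nondegenerate symmetric form on $V_{\mathbb C}/F^2$, which has rank two. The semisimple group $G$ acts there through $\mathrm{SO}_2$, hence trivially. By duality it acts trivially on $F^2$, so $G=1$. Then $F^3$ is flat, contradicting (∗).

**(3)** Take the family of smooth hyperplane sections. Its variable part $V$ is the vanishing cohomology. If $V\ne0$, its monodromy is absolutely irreducible, and is either finite or Zariski dense in the symplectic or orthogonal group [D2, I §5 and II 4.4.1]. In the second case Theorem A applies. In the first case the Hodge filtration is flat, so $V$ has a single Hodge type and is ordinary.

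**(4)** The monodromy is Zariski dense in the symplectic group, by a theorem of Katz (see [Z1, §1]). Apply Theorem A. ∎

## 8. Proof of Theorem E

The next lemma combines Frobenius descent, as in [ABL], with the degree estimate of [BMS].

**Lemma 8.1.** *Let $\kappa$ be a perfect field of characteristic $p$, let $P=\kappa[x_1,\dots,x_n]$, and let $f\in P$ have degree $d$. Suppose $P_f/P$ has $D$-module length at least $\ell$. Put $h_0=f$. There are polynomials $h_1,\dots,h_\ell$ of degree at most $d$ such that, for each $i\ge1$, the fraction $h_i/f$ is not a $\kappa$-linear combination of the elements $x^\alpha\partial^\beta(h_j/f)$ with $j<i$.*

*Proof.* Take $D$-submodules $P=N_0\subsetneq N_1\subsetneq\dots\subsetneq N_\ell$ of $P_f$, and elements $b_i/f^a\in N_i\setminus N_{i-1}$. Let $q$ be a power of $p$ greater than $a$ and all $\deg b_i$. Write
$$b_if^{q-a}=\sum_{0\le\alpha_1,\dots,\alpha_n<q}x^\alpha h_{i,\alpha}^q.$$
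Then $q\deg h_{i,\alpha}<q(d+1)$, so $\deg h_{i,\alpha}\le d$. Also $b_i/f^a=\sum_\alpha x^\alpha(h_{i,\alpha}/f)^q$.

The projection onto the coefficient of $x^\alpha$ is $P^q$-linear, so it is a differential operator. Hence every $(h_{i,\alpha}/f)^q$ lies in $N_i$. At least one does not lie in $N_{i-1}$. Let $h_i$ be the corresponding $h_{i,\alpha}$.

Put $N_i'=\{w\in P_f:w^q\in N_i\}$. This is a $P$-submodule containing $P$. It is stable under each $\partial_j$, because $(\partial_jw)^q=\partial_j^{[q]}(w^q)$, where $\partial_j^{[q]}$ is the divided power operator. Now $N'_{i-1}$ contains $h_j/f$ for $j<i$, but does not contain $h_i/f$. ∎

*Proof of Theorem E.* Put $\ell=1+\operatorname{length}N_g$ and $d=\deg g$. Let $B_0$ be generated by the coefficients of $g$ and the inverse of one nonzero coefficient of top degree. Let $\mathbb A$ be the affine space over $B_0$ of tuples $(h_1,\dots,h_\ell)$ of polynomials of degree at most $d$. Put $h_0=g$.

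Let $Z_m\subset\mathbb A$ be the set of points $z$ at which some $h_i/g$ is a $k(z)$-linear combination of the elements $x^\alpha\partial^\beta(h_j/g)$ with $j<i$ and $|\alpha|+|\beta|\le m$. After multiplying by $g^{m+1}$, this is a condition on ranks of matrices. So the $Z_m$ form an increasing sequence of constructible sets.

Every point $z$ of the generic fibre of $\mathbb A\to\operatorname{Spec}B_0$ lies in some $Z_m$. Otherwise an embedding $k(z)\to\mathbb C$ over $B_0$ would give a chain of $\ell$ strict inclusions of $D$-submodules of $N_g$.

The constructible topology is compact, so one $Z_m$ contains the whole generic fibre. By Chevalley's theorem, it contains all fibres over $\operatorname{Spec}B$, where $B=B_0[1/b]$ for some $b\ne0$. By Lemma 8.1, the length at each closed point of $\operatorname{Spec}B$ is less than $\ell$. ∎

**Remark.** The second part of [Bi, Question 1] asks whether equality holds at a dense set of closed points. This fails in general. For $g=x^4+y^4+z^4+xy^2z^2$, the length of $N_g$ is at least $5$ by [MO], while Bitoun's formula gives at most $4$ in large characteristic. By [Bi, Remark 2] and Theorem B, it does hold for cones over smooth projective hypersurfaces of positive dimension whose middle cohomology has $\mathfrak z$ of type $(0,0)$.
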